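# Total curvature, intersections and width of nodal lines: three problems of Bourgain and Rudnick

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a Laplace eigenfunction with eigenvalue $\lambda^2$ on a closed smooth surface. We prove that the total curvature of its nodal set is at most $C\lambda$ times the nodal length. This gives the sharp bound $C\lambda^2$ on every real-analytic surface and answers a question of Bourgain and Rudnick. On the flat torus we prove their conjecture that the nodal set meets every fixed curved arc at least $c\lambda$ times, by means of a uniform $L^4$ restriction theorem. We also prove their width conjecture for every eigenfunction with smooth nodal set, and improve the width exponent for all eigenfunctions from $1/3$ to $1/2$.

## 1. Results

Let $(M,g)$ be a closed connected smooth surface. Let $u\not\equiv0$ be real, with $\Delta u=-\lambda^2u$ and $\lambda>0$. Write $Z=\{u=0\}$, and let $|Z|$ be its length. A point of $Z$ is *singular* if $\nabla u=0$ there. There are finitely many singular points. At a zero of order $d$, the leading Taylor term of $u$ is harmonic and $2d$ nodal arcs meet [Ch].

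### 1.1 Total curvature

Let
$$K(u)=\int_Z|k_g|,$$
where $k_g$ is the geodesic curvature of the regular part of $Z$.

Bourgain and Rudnick [BR1] obtained $K(u)\le C\lambda^2$ on the flat torus and the round sphere, where nodal sets are algebraic. A related count on the torus appears in [RW]. They asked whether this estimate holds on general real-analytic surfaces, "or even, more modestly, any explicit bound" [BR1, §1.3]. I know of no earlier answer to either question.

**Theorem 1.** *On every closed connected smooth surface there is $C=C(M,g)$ such that every eigenfunction satisfies*
$$K(u)\le C\lambda\,|Z|.$$

Thus the average absolute curvature of the nodal line is $O(\lambda)$, as it is for random waves.

Donnelly and Fefferman [DF1] proved $|Z|\le C\lambda$ for analytic metrics, so we obtain the following.

**Corollary.** *On every closed real-analytic surface, $K(u)\le C\lambda^2$.*

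This is sharp, as $\cos nx+2\cos ny$ on the torus shows. For smooth metrics, the bound $|Z|\le C\lambda^{3/2}$ of [DF2, Do] gives $K(u)\le C\lambda^{5/2}$. The recent preprint [OA] proves $|Z|\le C\lambda$ for smooth metrics. Combined with that result, Theorem 1 gives $K(u)\le C\lambda^2$ on every closed smooth surface. Our proofs do not use [OA].

### 1.2 Nodal intersections

On $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$, an eigenfunction has the form
$$u=\sum_{\xi\in\mathcal E}a_\xi e^{i\xi\cdot x},\qquad \mathcal E=\{\xi\in\mathbb Z^2:|\xi|=\lambda\},\qquad \#\mathcal E\le C_\varepsilon\lambda^\varepsilon .$$

Let $\gamma$ be a fixed smooth curve with nonzero curvature. Bourgain and Rudnick [BR2] conjectured that $\#(Z\cap\gamma)\ge c\lambda$. They also conjectured that $\|u\|_{L^1(\gamma)}\ge c\|u\|_2$. They proved
$$\#(Z\cap\gamma)\ge c\lambda B_\lambda^{-5/2},\qquad \|u\|_{L^4(\gamma)}\le CB_\lambda^{1/4}\|u\|_2,$$
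where $B_\lambda$ is the largest number of points of $\mathcal E$ in an arc of size $\sqrt\lambda$. The known bound $B_\lambda\le C\log\lambda$ gives $c\lambda(\log\lambda)^{-5/2}$ intersections. Boundedness of $B_\lambda$ is an open case of the Cilleruelo–Granville conjecture. We prove both conjectures without it.

**Theorem 2.** *Let $\gamma\subset\mathbb T^2$ be a compact smooth curve with nowhere vanishing curvature. There are $c,C,\lambda_0>0$ such that every eigenfunction with $\lambda\ge\lambda_0$ satisfies*
$$c\|u\|_2\le\|u\|_{L^p(\gamma)}\le C\|u\|_2\quad(1\le p\le4),\qquad \#(Z\cap\gamma)\ge c\lambda .$$

The intersection bound extends to every smooth curve that is not a geodesic segment, by passing to a subarc. If the curve in Theorem 2 is analytic, the known upper bound [TZ, BR2] now gives $\#(Z\cap\gamma)\asymp\lambda$. For recent uniform $L^p$ bounds on the whole torus, see [XZ].

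### 1.3 Width

Following [BR1], a $C^2$ arc $\Gamma\subset\mathbb T^2$ of length $\ell<1$ is *regular* if, for some $\kappa>0$ with $2\kappa\ell<1$, its curvature lies between $\kappa$ and $2\kappa$. Its width satisfies $w(\Gamma)\asymp\kappa\ell^2$ [BR1, §3].

The main conjecture of [BR1] is that regular nodal arcs have $w(\Gamma)\le C_\varepsilon\lambda^{-1+\varepsilon}$. That paper proves this for almost all eigenvalues. For arbitrary eigenvalues it proves the exponent $1/3$, and the exponent $1/2$ outside a negligible part of the nodal set.

**Theorem 3.** *Let $\Gamma$ be a regular arc in the nodal set of an eigenfunction on $\mathbb T^2$, and let $n$ be the number of singular points on $\Gamma$. For every $\varepsilon>0$,*
$$w(\Gamma)\le C_\varepsilon\lambda^{-1+\varepsilon}\min\Big(1+n,\ \frac1{\kappa\ell}\Big)\qquad\text{and}\qquad w(\Gamma)\le C_\varepsilon\lambda^{-1/2+\varepsilon}.$$

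So the width conjecture holds, with a uniform constant, for every eigenfunction whose nodal set is smooth. Such eigenfunctions form an open dense subset of *every* eigenspace.

I do not prove the width conjecture in full. The remaining case consists of arcs that turn through an angle less than $\lambda^{-\delta}$ and also contain more than $\lambda^\delta$ singular points, for some fixed $\delta>0$.

Theorem 1 is proved in §§2–3, Theorem 2 in §4 and Theorem 3 in §5. The three proofs are independent, and each has its own notation.

## 2. A local bound for total curvature

Let $B_r\subset\mathbb C$ be the disc of radius $r$ about $0$.

We will express the curvature of a nodal line through a meromorphic function $P$ with positive residues. The following lemma says that $P'/P^2$ is close to a nonpositive real number. The error has an almost linear integral bound, however the poles cluster.

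**Lemma 4.** *Let $z_1,\dots,z_n\in B_3$, with repetitions allowed, and let $G\ge2$. Let $H$ be holomorphic on $B_2$ with $|H|,|H'|\le G$, and put*
$$P=H+\sum_{j=1}^n\frac1{z-z_j}.$$
*There are smooth functions $Q\ge0$ and $D\ge1$ on $B_2\setminus\{z_j\}$ such that, with $\Lambda=(|P|^2+D)^{1/2}$:*

*(a) $|P'\bar P/P+Q|\le5D$ wherever $P\neq0$;*

*(b) $|\nabla D|\le C\Lambda D$ and $|\nabla\Lambda|\le C\Lambda^2$;*

*(c) $\int_{B_2}D\le C\big(G+n\log^2(2+n)\big)$.*

*Proof.* Put $w_j=1/(z-z_j)$ and
$$S=G+\sum_j|w_j|,\qquad Q=\sum_j|w_j|^2,\qquad v=\frac1S\sum_j|w_j|w_j,$$
$$D=G+\frac1S\Big(GQ+\sum_{i,j}|z_i-z_j|\,|w_i|^2|w_j|^2\Big).$$
We have $S(w_i-v)=Gw_i+\sum_j|w_j|(w_i-w_j)$ and $|w_i-w_j|=|z_i-z_j||w_i||w_j|$. Hence
$$\sum_i|w_i||w_i-v|\le D,\qquad G|v|\le D.$$

(a) It follows that
$$|P'+vP|=\Big|H'+vH-\sum_i w_i(w_i-v)\Big|\le3D,$$
$$|\bar vP-Q|=\Big|\bar vH+\sum_i w_i(\bar v-\bar w_i)\Big|\le2D. \tag{1}$$
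Multiply the first expression by $\bar P/P$ and conjugate the second. This gives (a).

(b) Since $|v|\le\sqrt Q$, inequality (1) gives $Q\le\sqrt Q\,|P|+2D$. Thus $\sqrt Q\le C\Lambda$ and $|P'|\le G+Q\le C\Lambda^2$.

Also $|\nabla|w_j||\le\sqrt Q\,|w_j|$. The function $D-G$ is a quotient of polynomials in the $|w_j|$ with nonnegative coefficients, of degrees at most $4$ and $1$. So $|\nabla D|\le5\sqrt Q\,D$, and both bounds follow.

(c) For each $j$,
$$\int_{B_2}\frac{G|w_j|^2}{S}\le2\pi\int_0^5\frac{G\,dr}{Gr+1}=2\pi\log(1+5G).$$
The sum of these terms is at most $C(G+n\log(2+n))$.

Now take a pair $i,j$ with $d=|z_i-z_j|>0$. By symmetry it suffices to integrate over the set where $r:=|z-z_i|\le|z-z_j|$. Let $\nu=\#\{l:|z_l-z_i|\le d\}$. On that set,
$$|z-z_j|\ge\frac{r+d}3,\qquad S\ge\max\Big(\frac1r,\frac\nu{r+d}\Big).$$
The contribution of the pair is therefore at most
$$C\int_0^\infty\frac{d}{r(r+d)^2}\min\Big(r,\frac{r+d}\nu\Big)dr\le C\,\frac{1+\log\nu}{\nu}.$$
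For fixed $i$, the $l$-th nearest point $z_j$ has $\nu\ge l$. Summing over $j$ gives $C\log^2(2+n)$, and summing over $i$ proves (c). ∎

**Proposition 5.** *There is $\varepsilon_0>0$ with the following property. Let $u\not\equiv0$ be a real solution of $\Delta u+Vu=0$ in $B_6$, where $V$ is real and smooth and $\|V\|_{C^1(B_6)}\le\varepsilon_0$. Let $\Psi$ be subharmonic in $B_6$, with*
$$\big|\Psi-\log(|u|+|\nabla u|)\big|\le b\quad\text{a.e.},$$
*and let $m=\Delta\Psi(B_5)$. Then the Euclidean curvature $k$ of $Z=\{u=0\}$ satisfies*
$$\int_{Z\cap B_1}|k|\le C_b\Big(1+\|\nabla\Psi\|_{L^1(B_5)}+m\log^2(2+m)\Big).$$

*Proof.* **Step 1: a holomorphic substitute for the gradient.** We divide by a positive solution, as in [NPS], and use the Bers–Vekua similarity principle. The positive solution is chosen at random.

Let $\phi_0,\phi_1,\phi_2$ solve the same equation in $B_6$ with boundary values $1,x,y$. They are within $C\varepsilon_0$ of $1,x,y$ in $C^2(B_5)$. For $a\in\mathbb R^2$ with $|a|\le1/20$, define on $B_5$
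$$\phi_a=\phi_0+a_1\phi_1+a_2\phi_2\ge\tfrac12,\qquad \beta_a=\frac{\partial\phi_a}{\phi_a},\qquad \omega_a=\partial u-\beta_au,$$
where $\partial=\partial/\partial z$. Since $\bar\partial\beta_a=-V/4-|\beta_a|^2$, we have
$$\bar\partial\omega_a=-\beta_a\bar\omega_a .$$

For fixed $z$, the map $a\mapsto\beta_a(z)$ is $C^1$-close to
$$a\mapsto\frac{a_1-ia_2}{2(1+a_1x+a_2y)}.$$
It is therefore bounded and bi-Lipschitz, uniformly in $z$. If $a$ is uniformly distributed, then $\beta_a(z)$ has bounded density and bounded support. At every nonsingular point it follows that
$$\mathbb E\,\big|\log|\omega_a(z)|-\log(|u(z)|+|\nabla u(z)|)\big|\le C.$$
Indeed, this is immediate if $|u|/|\nabla u|$ is small. Otherwise it follows from the local integrability of the logarithm.

By Fubini's theorem we can fix $a$ so that $\omega=\omega_a$ satisfies $\|\log|\omega|-\Psi\|_{L^1(B_5)}\le C$.

Let $\nu=-\beta_a\bar\omega/\omega$, with $\nu=0$ where $\omega=0$. Let $s$ be the Cauchy transform of $\nu\mathbf 1_{B_5}$, so that $\bar\partial s=\nu$ in $B_5$. Then $|s|\le C$, and $\|\nabla s\|_{L^3(B_5)}\le C$ by the Calderón–Zygmund inequality. The function $F=\omega e^{-s}$ is holomorphic in $B_5$, and
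$$\|\log|F|-\Psi\|_{L^1(B_5)}\le C. \tag{2}$$

Let $z_1,\dots,z_n$ be the zeros of $F$ in $B_3$, with multiplicity. Put $G=C_1(1+\|\nabla\Psi\|_{L^1(B_5)})$, with $C_1$ large. Test $\Delta\log|F|$ against a cutoff equal to $1$ on $B_3$ and supported in $B_4$. By (2),
$$n\le C(1+m),\qquad n\le C(1+\|\nabla\Psi\|_{L^1(B_5)}). \tag{3}$$

The function $\log|F|-\sum\log|z-z_j|$ is harmonic in $B_3$. By (2), (3) and Poincaré's inequality, its $L^1(B_3)$ distance to the constants is at most $C(1+\|\nabla\Psi\|_{L^1(B_5)})$. Interior estimates give
$$P:=\frac{F'}F=H+\sum_j\frac1{z-z_j},\qquad |H|,|H'|\le G\ \text{ on }B_{5/2}.$$
In particular $\|P\|_{L^{3/2}(B_{5/2})}\le CG$.

On $B_3\setminus\{z_j\}$, the functions $s$ and $\nu$ are smooth, and $|\nabla\nu|\le C(1+|P|+|\nabla s|)$. Since $\nu$ is bounded, it lies in $W^{1,3/2}(B_{5/2})$ with norm at most $CG$. Interior regularity for $\bar\partial s=\nu$ gives
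$$\|\nabla^2s\|_{L^{3/2}(B_2)}\le CG. \tag{4}$$

**Step 2: integrals over $Z$.** Let $f\ge0$ be locally Lipschitz on $B_2\setminus\{z_j\}$. We claim the following variant of Dong's integral formula [Do]:
$$\int_{Z\cap B_{3/2}}f\le C\int_{B_2}\Big(|\nabla f|+f\,(1+|P|+|\nabla s|)\Big). \tag{5}$$

The unit vector field $X=\bar\omega/|\omega|$ equals $\nabla u/|\nabla u|$ on the regular part of $Z$. It satisfies $|\nabla X|\le C(|P|+|\nabla s|)$. Apply the divergence theorem on $\{u<0\}$ to $\min(f,T)X$, multiplied by a cutoff between $B_{3/2}$ and $B_2$ and by cutoffs removing $\delta$-discs about the $z_j$. The latter cutoffs cost $O(nT\delta)$. Letting $\delta\to0$ and then $T\to\infty$ proves (5).

Take $Q,D,\Lambda$ from Lemma 4. For $f=D/\Lambda$ we have
$$|\nabla f|\le CD,\qquad f(1+|P|)\le 2D,\qquad f|\nabla s|\le D+|\nabla s|^2.$$
For $f=1+|\nabla s|$, we use (4) and Hölder's inequality with exponents $3/2$ and $3$. These two applications of (5) give
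$$\int_{Z\cap B_{3/2}}\Big(1+|\nabla s|+\frac D\Lambda\Big)\le C\big(G+n\log^2(2+n)\big). \tag{6}$$

**Step 3: a bounded quantity that decreases when the line turns.** Parametrize a nonsingular arc of $Z$ by arclength, and denote the derivative by a dot. Let $\tau\in\mathbb C$ be the unit tangent, so that $\dot\tau=ik\tau$.

On $Z$ we have $\omega=\partial u$, so $\operatorname{Re}(\omega\tau)=0$. Thus $\arg(Fe^s\tau)$ is constant along the arc. Differentiating gives
$$|k+\operatorname{Im}(P\tau)|\le|\nabla s|. \tag{7}$$

If $P\equiv0$, the proposition follows from (3), (6) and (7). Otherwise the zeros of $P$ are isolated. Away from them write $P\tau=|P|e^{i\alpha}$ with $\alpha\in(-\pi,\pi]$. For a continuous local branch of the angle,
$$\dot\alpha=k+\operatorname{Im}\frac{\tau P'}{P}=k+\operatorname{Im}\Big(\frac{e^{i\alpha}}{|P|}\cdot\frac{P'\bar P}P\Big).$$
By (7) and Lemma 4(a),
$$\Big|\dot\alpha+\Big(|P|+\frac Q{|P|}\Big)\sin\alpha\Big|\le|\nabla s|+\frac{5D}{|P|}.$$

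The function $|\alpha|$ is locally Lipschitz, with derivative $\operatorname{sgn}(\sin\alpha)\,\dot\alpha$ almost everywhere. Since $Q\ge0$,
$$|\operatorname{Im}(P\tau)|\le-\frac d{dt}|\alpha|+|\nabla s|+\frac{5D}{|P|}. \tag{8}$$

Put $\zeta=|P|^2/\Lambda^2=1-D/\Lambda^2$ and $\mathcal L=\zeta|\alpha|$, with $\mathcal L=0$ at zeros of $P$. Then $\mathcal L$ is locally Lipschitz on the whole arc, and $0\le\mathcal L\le\pi$. Lemma 4(b) gives $|\nabla\zeta|\le CD/\Lambda$. Also $(1-\zeta)|P|\le D/\Lambda$. Multiplying (8) by $\zeta$ and using (7), we obtain
$$|k|\le-\dot{\mathcal L}+C\Big(|\nabla s|+\frac D\Lambda\Big)\quad\text{a.e.} \tag{9}$$

Multiply (9) by a cutoff $0\le\eta\le1$ equal to $1$ on $B_1$ and supported in $B_{3/2}$. Integrate by parts along each nonsingular arc. Each end at a singular point contributes at most $\pi$.

A zero of $u$ of order $d\ge2$ is a zero of $F$ of order $d-1$, and it carries $2d\le4(d-1)$ ends. So there are at most $4n$ such ends, and
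$$\int_{Z\cap B_1}|k|\le4\pi n+C\int_{Z\cap B_{3/2}}\Big(1+|\nabla s|+\frac D\Lambda\Big).$$
Now (6) and (3) finish the proof. ∎

## 3. Proof of Theorem 1

In this section constants depend on $(M,g)$.

**Step 1: Dong's function.** Following [Do], put
$$q=|\nabla u|^2+\tfrac12\lambda^2u^2,\qquad \Phi=\tfrac12\log q.$$
Let $A$ be the trace-free Hessian of $u$, and $\mathsf K$ the Gauss curvature. Then $\nabla q=2A\nabla u$, so $|\nabla q|^2=2|A|^2|\nabla u|^2\le2|A|^2q$. Bochner's formula gives
$$\Delta q=2|A|^2+(2\mathsf K-\lambda^2)|\nabla u|^2.$$
Hence $\Delta\Phi\ge-C_0\lambda^2$ off the singular points. Since $\Phi\to-\infty$ at those points, the inequality holds in the sense of distributions. Therefore
$$\mu=\Delta\Phi+C_0\lambda^2\,dA$$
is a positive measure of total mass $C\lambda^2$. Put $I=\int_M|\nabla\Phi|$. Green's representation gives $I\le C\lambda^2$.

**Step 2: summing the local bounds.** Fix a finite atlas of isothermal charts, in which $g=e^{2\varphi}|dz|^2$. Let $r=\varepsilon/\lambda$, with $\varepsilon$ small and fixed. Cover $M$ by $O(\lambda^2)$ coordinate discs $U_i$ of radius $r$. Choose them so that the discs $6U_i$ have bounded overlap and lie in fixed compact subsets of the charts.

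Rescale $U_i$ to $B_1$. Then $\Delta u+Vu=0$ with $V=\varepsilon^2e^{2\varphi}$. Proposition 5 applies with $\Psi=\Phi+\log r+C|z|^2$.

Euclidean total curvature is invariant under scaling, and $|k_g|\,ds_g\le|k|\,ds+C\,ds_g$. Writing $m_i=\mu(5U_i)$, we get
$$K(u)\le C\Big(|Z|+\lambda^2+\lambda I+\sum_im_i\log^2(2+m_i)\Big). \tag{10}$$

**Step 3: large masses are rare.** Let $\delta>0$ be small and let $t\ge\delta^{-2}$. Put
$$M_t=\sum_{m_i\ge t}m_i,\qquad R=\frac{\delta\sqrt t}{\lambda},\qquad \chi=\Big(1-\frac1R\operatorname{dist}\Big(\cdot\,,\bigcup_{m_i\ge t}5U_i\Big)\Big)_+ .$$
At most $M_t/t$ indices occur, and $R\ge r$. So the support of $\chi$ has area at most $CR^2M_t/t$. By bounded overlap,
$$M_t\le C\int\chi\,d\mu\le C\lambda^2\int\chi+C\int|\nabla\chi||\nabla\Phi|\le C\delta^2M_t+\frac{C\lambda I}{\delta\sqrt t}.$$
Fix $\delta$ so that the first term on the right can be absorbed. Then $M_t\le C\lambda I\,t^{-1/2}$. Summing over dyadic $t$ gives
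$$\sum_im_i\log^2(2+m_i)\le C(\lambda^2+\lambda I). \tag{11}$$

**Step 4: comparison with length.** We use a theorem of Roy-Fortin [RF, Theorem 1], which was proposed in [NPS, §7.3]. It gives constants $k_0>0$ and $\alpha\in(0,1)$ such that, with $\varrho=k_0/\lambda$,
$$\int_M\beta(p)\,dA(p)\le C\Big(1+\frac{|Z|}\lambda\Big),\qquad \beta(p)=\log\frac{\sup_{B(p,\varrho)}|u|}{\sup_{B(p,\alpha\varrho)}|u|}.$$

Fix $\alpha'\in(\alpha,1)$ and let $\lambda$ be large. The interior gradient estimate gives
$$\sup_{B(p,\alpha'\varrho)}\Phi-\sup_{B(p,\alpha\varrho)}\Phi\le\beta(p)+C.$$

By the Riesz representation, a subharmonic function $v\le0$ on $B_1$ with $\sup_{B_t}v\ge-h$, where $t<1$, satisfies $\|\nabla v\|_{L^1(B_t)}\le C_th$. We apply this in rescaled isothermal coordinates. There the geodesic discs are almost round, and $\Phi$ becomes subharmonic after adding a bounded quadratic function. We obtain
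$$\int_{B(p,\alpha\varrho)}|\nabla\Phi|\le C\varrho\,(1+\beta(p)).$$
Integration in $p$ gives
$$I\le C(\lambda+|Z|). \tag{12}$$
For bounded $\lambda$, (12) follows from $I\le C\lambda^2$.

By (10), (11) and (12), $K(u)\le C(\lambda^2+\lambda|Z|)$. Brüning's bound $|Z|\ge c\lambda$ [Br] completes the proof. ∎

## 4. Proof of Theorem 2

The proof in [BR2] expands $u^2$ and studies sums of lattice points on an arc. We expand $|u|^2$ on each arc instead, and show that the differences are uniformly sparse.

Three distinct points of $\mathcal E$ span a triangle of area at least $1/2$. The product of its sides is therefore at least $2\lambda$; this is Jarník's argument. Split the circle into four quarters, and in each quarter separate the odd-numbered points from the even-numbered ones. This partitions $\mathcal E$ into eight sets $\mathcal A$. Each lies in a quarter circle and is $\lambda^{1/3}$-separated.

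**Lemma 6.** *Let $\mathcal A$ be such a set, let $V=\lambda^{1/600}$, and let $\lambda$ be large. For any disc of radius $V$, at most $12$ ordered pairs of distinct points $\xi,\xi'\in\mathcal A$ have $\xi-\xi'$ in that disc.*

*Proof.* Suppose there are $13$ such pairs, with differences $d_j=\xi_j-\xi_j'$. Then $|d_j|\ge\lambda^{1/3}$ and $|d_j-d_l|\le2V$. Identify $\mathbb Z^2$ with $\mathbb Z[i]$.

*No two $d_j$ are parallel.* Two parallel chords of a quarter circle have endpoints $\lambda e^{i(\phi\pm a)}$ and $\lambda e^{i(\phi\pm b)}$, with the same $\phi$ and with $|a|,|b|\le\pi/4$. For distinct ordered pairs we have $a\ne b$, and
$$|d_j-d_l|=2\lambda|\sin a-\sin b|\ge\lambda|a-b|\ge|\xi_j-\xi_l|\ge\lambda^{1/3}.$$
This exceeds $2V$.

*The primitive parts are large.* Write $d_j=m_jp_j$, where $m_j\in\mathbb Z$ and $p_j$ is a primitive vector. For $j\ne l$,
$$1\le|\det(p_j,p_l)|\le|p_j||p_l|\,\frac{|d_j-d_l|}{|d_j|}.$$
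So $|p_j||p_l|\ge\lambda^{1/3}/(2V)$. Multiplying over all pairs gives
$$\prod_{j=1}^{13}|p_j|\ge\Big(\frac{\lambda^{1/3}}{2V}\Big)^{13/2}. \tag{13}$$

*They are almost coprime divisors of $2\lambda^2$.* The integer vector $\xi_j+\xi_j'$ is orthogonal to $p_j$. It therefore equals $n_j\,ip_j$ for some $n_j\in\mathbb Z$. Thus $2\xi_j=(m_j+in_j)p_j$, and $p_j$ divides $2\xi_j\bar\xi_j=2\lambda^2$ in $\mathbb Z[i]$.

Also $\gcd(p_j,p_l)$ divides $d_j-d_l\ne0$, so its modulus is at most $2V$. We now compare exponents at each Gaussian prime, a standard device for divisors in short intervals (compare [CC]). This gives
$$\prod_j|p_j|\le|\operatorname{lcm}(p_1,\dots,p_{13})|\prod_{j<l}|\gcd(p_j,p_l)|\le2\lambda^2(2V)^{78}. \tag{14}$$

Together, (13) and (14) give $\lambda^{1/6}\le CV^{84.5}$. This is false for large $\lambda$. ∎

Let $\sigma$ be arclength measure on $\gamma$. Van der Corput's lemma gives $|\hat\sigma(v)|\le C(1+|v|)^{-1/2}$. For $u_{\mathcal A}=\sum_{\xi\in\mathcal A}a_\xi e^{i\xi\cdot x}$, write
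$$|u_{\mathcal A}|^2=\sum_{\xi\in\mathcal A}|a_\xi|^2+h,\qquad h=\sum_{\xi\ne\xi'}a_\xi\bar a_{\xi'}e^{i(\xi-\xi')\cdot x}.$$

Consider the Gram matrix in $L^2(\sigma)$ of the exponentials in $h$, indexed by ordered pairs. By Lemma 6, its absolute row sums are at most
$$C\big(12+(\#\mathcal E)^2V^{-1/2}\big)\le C.$$
Schur's test gives
$$\int|h|^2d\sigma\le C\sum_{\xi,\xi'}|a_\xi|^2|a_{\xi'}|^2\le C\|u\|_2^4.$$
Adding the eight pieces, we conclude that
$$\|u\|_{L^4(\gamma)}\le C\|u\|_2. \tag{15}$$

We now use two theorems of Bourgain and Rudnick, valid for such $\gamma$ and large $\lambda$:
$$\|u\|_{L^2(\gamma)}\ge c\|u\|_2\qquad\text{[BR3]},$$
$$\#(Z\cap\gamma)\ge c\lambda\Big(\frac{\|u\|_{L^1(\gamma)}}{\|u\|_2}\Big)^5\qquad\text{[BR2, Theorem 1.2]}.$$

Hölder's inequality gives $\|u\|_{L^2(\gamma)}^3\le\|u\|_{L^1(\gamma)}\|u\|_{L^4(\gamma)}^2$. With the first theorem and (15), this yields $\|u\|_{L^1(\gamma)}\ge c\|u\|_2$. The second theorem then gives $\#(Z\cap\gamma)\ge c\lambda$. ∎

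## 5. Proof of Theorem 3

We prove a statement that involves no arithmetic. In it, the condition $\ell<1$ is dropped from the definition of a regular arc.

**Theorem 7.** *Let $u=\sum_{j=1}^Na_je^{i\xi_j\cdot x}\not\equiv0$ be real on $\mathbb R^2$, where $\xi_j\in\mathbb R^2$ and $|\xi_j|=\lambda$. Let $\Gamma$ be a regular nodal arc containing $n$ singular points. Then, with an absolute constant $C$,*
$$\text{(a)}\quad\lambda\kappa^2\ell^3\le CN^{14},\qquad\qquad\text{(b)}\quad\lambda\kappa\ell^2\le C(N^8+N^3n).$$

Theorem 3 follows because $N\le C_\varepsilon\lambda^\varepsilon$ and $w\asymp\kappa\ell^2$. For its last assertion, note that $w^2\le C\kappa^2\ell^3$ when $\ell<1$.

### 5.1 A weighted norm

For $L\ge1$, put
$$W(x)=(1+|x|/L)^{2N},\qquad \|f\|=\sup_{x\in\mathbb R}\frac{|f(x)|}{W(x)}.$$
Then $W(x+t)\le W(x)W(t)$. This norm lets us work relative to the local size of $u$, however small that is.

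**Lemma 8.** *Let $f$ be an exponential sum on $\mathbb R$ with at most $N$ real frequencies.*

*(i) The supremum defining $\|f\|$ is attained in $[-AL,AL]$, where $A\ge1$ is absolute.*

*(ii) For every $r>0$, we have $|f(0)|^2\le\frac Nr\int_{-r}^r|f|^2$.*

*Proof.* (i) The Turán–Nazarov inequality [Na] states that
$$\sup_{[-R,R]}|f|\le(A_0R/L)^{N-1}\sup_{[-L,L]}|f|\qquad(R\ge L),$$
with $A_0\ge1$ absolute. So $|f(x)|/W(x)\le(4A_0L/|x|)^N\|f\|$ for $|x|\ge L$. Take $A=8A_0$.

(ii) This is a known Nikolskii-type inequality (see [Er]), and the proof is short. Let $(e_i)$ be an orthonormal basis in $L^2[0,r]$ of the span of the exponentials. Some $t\in[0,r]$ has $\sum|e_i(t)|^2\le N/r$. Apply Cauchy–Schwarz at the point $t$ to $f(\cdot-t)$, which lies in the same span. ∎

For a multiplier $m$, define its kernel $\check m$ by $m(\alpha)=\int\check m(t)e^{-i\alpha t}dt$.

Suppose that $m$ is supported in an interval of length $4\delta$, that $|m^{(j)}|\le bT^j$ for $0\le j\le2N+4$, and that $L\ge2NT$. Then
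$$|\check m(t)|\le Cb\delta\min(1,T/|t|)^{2N+4},\qquad W(t)\le e\max(1,|t|/T)^{2N}. \tag{16}$$
Consequently
$$\int|\check m|\,W\le Cb\delta T,\qquad\int|t|\,|\check m|\,W\le Cb\delta T^2. \tag{17}$$

Fix a cutoff $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, with $|\chi^{(j)}|\le(CN)^j$ for $j\le2N+4$. One obtains it by convolving an indicator function with $2N+4$ bumps of width $c/N$.

### 5.2 Set-up

Rescale so that $\lambda=1$, and put $\theta=\kappa\ell$. We will choose a point $p$ in the middle third of $\Gamma$. We use coordinates centred at $p$, with the $x$-axis tangent to $\Gamma$. The arc then contains a graph
$$y=h(x),\quad |x|\le\ell/10,\qquad h(0)=h'(0)=0,\qquad|h''|\le3\kappa.$$
In these coordinates write $\xi_j=(\alpha_j,\beta_j)=(\cos\vartheta_j,\sin\vartheta_j)$. As $p$ moves along $\Gamma$, the angles $\vartheta_j$ rotate together. Their speed is at least $\kappa$, and the total rotation is less than $1$.

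Suppose that $2AL\le\ell/10$. Put $J=[-2AL,2AL]$ and $Y=6\kappa A^2L^2$. On $J$ we have $|h|\le Y$ and $|h'|\le C\kappa L$. Define
$$\mathcal M=\max_{|y|\le Y}\|u_y(\cdot,y)\|.$$
We have $\mathcal M>0$, since otherwise $u$ would vanish on an open set. By Lemma 8(i), there are $|x_0|\le AL$ and $|y_1|\le Y$ with
$$|u_y(x_0,y_1)|=\mathcal MW(x_0).$$

Since $u$ vanishes on the graph,
$$|u(x,y)|\le|y-h(x)|\,\mathcal MW(x)\qquad(x\in J,\ |y|\le Y). \tag{18}$$
Using Lemma 8(i) again,
$$\|u(\cdot,y)\|\le2Y\mathcal M\qquad(|y|\le Y). \tag{19}$$

### 5.3 Proof of (a)

We choose the tangent so that no frequency is nearly the reflection of another. The normal derivative can then be recovered from the values of $u$ on one horizontal line.

Let $\rho=c\theta/N^2$, with $c$ small. For each pair $j,l$, including $j=l$, the points $p$ with $|\sin\frac{\vartheta_j+\vartheta_l}2|<\rho$ have total length at most $C\rho/\kappa$. So we can choose $p$ outside all these sets. Then $|\beta_j|\ge\rho$ for every $j$. If $\beta_j\beta_l<0$, then
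$$|\alpha_j-\alpha_l|=\Big|\sin\frac{\vartheta_j+\vartheta_l}2\Big|\,|\xi_j-\xi_l|\ge\rho|\beta_j|. \tag{20}$$

Take $L=C_1N^3/\rho^2$, with $C_1$ a large absolute constant. Then
$$\frac L\ell\le\frac{CN^7}{\kappa^2\ell^3},\qquad Y\rho\le\frac{CN^{12}}{\kappa^2\ell^3}.$$
We may assume that $2AL\le\ell/10$ and $Y\rho\le1$, since otherwise (a) already holds.

Put $y_0=h(x_0)$. Using (18) for $|t|\le L$ and (19) for $|t|>L$, we get
$$|u(x_0-t,y_0)|\le C\kappa L\,|t|\,W(t)\,\mathcal MW(x_0)\qquad(t\in\mathbb R). \tag{21}$$

Let $\delta_j=\rho|\beta_j|/100\le\beta_j^2/100$, and let $\chi_j(\alpha)=\chi((\alpha-\alpha_j)/\delta_j)$. We record three facts.

1. On the complex disc $|\alpha-\alpha_j|\le3\delta_j$ we have $|1-\alpha^2-\beta_j^2|\le9\delta_j$. So the branch $b_j(\alpha)$ of $\sqrt{1-\alpha^2}$ with $b_j(\alpha_j)=\beta_j$ is holomorphic there, and $|b_j-\beta_j|\le\rho$.
2. If $\alpha_l\in\operatorname{supp}\chi_j$, then $\beta_j\beta_l>0$ by (20). Hence $b_j(\alpha_l)=\beta_l$.
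3. If the supports of $\chi_j$ and $\chi_l$ meet, then $|\beta_j^2-\beta_l^2|\le(\beta_j^2+\beta_l^2)/25$. Hence $\delta_j\asymp\delta_l$.

Define
$$m_j=i\,b_j\,e^{ib_j(y_1-y_0)}\,\chi_j\prod_{l<j}(1-\chi_l).$$
By fact 2, $\sum_jm_j(\alpha_l)=i\beta_le^{i\beta_l(y_1-y_0)}$ for every $l$. Therefore
$$u_y(x_0,y_1)=\sum_j\int\check m_j(t)\,u(x_0-t,y_0)\,dt. \tag{22}$$

By fact 1 and $Y\rho\le1$, the holomorphic factor in $m_j$ is bounded by $C|\beta_j|$ on its disc. Cauchy's estimates, fact 3 and Leibniz's rule give
$$|m_j^{(k)}|\le C|\beta_j|\,T_j^k\quad(0\le k\le2N+4),\qquad T_j=CN^2/\delta_j.$$
For large $C_1$ we have $L\ge2NT_j$. So (17) gives $\int|t||\check m_j|W\le CN^4/\rho$.

Insert this and (21) into (22), and divide by $\mathcal MW(x_0)$. We obtain
$$1\le\frac{C\kappa LN^5}\rho\le\frac{CN^{14}}{\kappa^2\ell^3}.$$
This proves (a). ∎

### 5.4 Proof of (b)

Between singular points, the normal derivative keeps one sign. This conflicts with a spectral gap, as in the Sturm–Hurwitz theorem.

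Put
$$\rho=c\theta/N,\qquad T=(2N+4)/\rho,\qquad L=C_1NT,$$
with $c$ small and $C_1$ large. Suppose that $\kappa\ell^2\ge C_2(N^8+N^3n)$, where $C_2$ is large in terms of $C_1$. Then
$$\frac{(n+1)L}\ell\le\frac{CC_1}{C_2},\qquad Y\le\frac{CC_1^2N^6}{\kappa\ell^2}\le\frac{CC_1^2}{C_2N^2}. \tag{23}$$

The points $p$ at which some $|\alpha_j|<\rho$ have total length at most $CN\rho/\kappa\le\ell/10$. The points $p$ for which the graph over $J$ contains a singular point have total length at most $CnL\le\ell/10$. Choose $p$ outside both sets. Then $u_y(x,h(x))\ne0$ on $J$, and we may assume it is positive.

Apply (17) to the multiplier $(\alpha^2-1)\chi(\alpha)$, which sends $u(\cdot,y)$ to $u_{yy}(\cdot,y)$. With (19), this gives
$$\|u_{yy}(\cdot,y)\|\le CNY\mathcal M\qquad(|y|\le Y).$$
Integrate vertically from the graph. The function
$$f(t)=\frac{u_y(x_0+t,y_1)}{\mathcal MW(x_0)}$$
then satisfies
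$$|f(0)|=1,\qquad|f|\le W\ \text{ on }\mathbb R,\qquad f\ge-CNY^2W\ \text{ on }[-L,L].$$

Let
$$\varphi(t)=\Big(\frac{\sin(t/T)}{t/T}\Big)^{2N+4}\ge0 .$$
Its Fourier transform vanishes outside $(-\rho,\rho)$, so $\int f\varphi=0$. By (16), $W\varphi\le e\min(1,T/|t|)^4$. Writing $f_-$ for the negative part of $f$, we get
$$\int|f|\varphi=2\int f_-\,\varphi\le CT\big(NY^2+(T/L)^3\big).$$

For $|t|\le T/\sqrt N$, the function $\varphi$ is bounded below by a positive absolute constant, and $|f|\le e$. Lemma 8(ii) therefore gives $\int|f|\varphi\ge C^{-1}TN^{-3/2}$. Hence
$$N^{-3/2}\le C\big(NY^2+(C_1N)^{-3}\big),$$
where $C$ does not depend on $C_1$ or $C_2$.

For large $C_1$, this forces $Y\ge C^{-1}N^{-5/4}$. For large $C_2$, that contradicts (23). This proves (b). ∎
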